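\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\title{An Infinite Finitely Generated Torsion Group Acting on the $3$-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd prime $p$, we construct a faithful action of an infinite $2$-generator $p$-group on the $3$-sphere as a uniform limit of Dehn fillings of a Schottky group, which answers the Burnside problem for homeomorphism groups negatively in dimension three.
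\end{abstract}
\maketitle

\section{Introduction}

Let $\Sph^n$ denote the round sphere of dimension $n$, and write $\Homeo^+(\Sph^n)$ for its group of orientation-preserving homeomorphisms. A group is a \textit{torsion group} if all its elements have finite order, and a \textit{$p$-group} if all these orders are powers of the prime $p$.

Finitely generated torsion groups can be infinite, by Golod and by Novikov and Adian, but linear ones are finite, by Schur. The \textit{Burnside problem for homeomorphism groups}, attributed to Ghys and Farb, asks whether a finitely generated torsion group of homeomorphisms of a compact connected manifold must be finite; see \cite[Question 13.2]{Fis} and \cite[Question 1.2]{HKR}.

The answer is yes for the circle, by H\"older's theorem. Guelman and Liousse \cite{GL} proved the same for orientable surfaces of genus at least two, and Seo \cite{Seo} for all closed surfaces of negative Euler characteristic. On $\Sph^2$, finiteness is known for $2$-groups of bounded exponent, by Conejeros \cite{Con}, and for groups of area-preserving diffeomorphisms of bounded exponent, by Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR}. The latter authors also treat closed hyperbolic manifolds of dimension at least three, and measure-preserving actions on tori. We show that the answer is no for the $3$-sphere.

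\begin{theorem}\label{main}
For every odd prime $p$, there are an infinite $p$-group $\Gamma$ generated by two elements and an injective homomorphism
\[
\Gamma\to\Homeo^+(\Sph^3).
\]
\end{theorem}

By suspension, $\Gamma$ acts faithfully on $\Sph^n$ for all $n\geq 3$. Seo \cite{Seo} conjectured a positive answer for every closed connected manifold, and Theorem \ref{main} shows that this fails already in dimension three. Among closed connected manifolds of smaller dimension, only the four surfaces of nonnegative Euler characteristic could carry such an action. Our construction gives no bound on the orders and no regularity beyond continuity, which leaves the following.

\begin{question}
Can an infinite finitely generated torsion group act faithfully on $\Sph^3$
\begin{enumerate}
\item if it has bounded exponent?
\item by $C^1$ diffeomorphisms?
\end{enumerate}
\end{question}

The group comes from the scheme of Gromov \cite{Gro}, Olshanskii \cite{Ols} and Delzant \cite{Del}. It is the limit of hyperbolic groups
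\[
G_0\to G_1\to G_2\to\cdots,\qquad G_{k+1}=G_k/\langle\!\langle u_k^{n_k}\rangle\!\rangle,
\]
where $G_0$ is free. We let $G_0$ act on $\Sph^3$ as a Schottky group, and pass from $G_k$ to $G_{k+1}$ in three steps. We remove a tube around a $u_k$-invariant line, together with its translates, and divide by the normal closure of $u_k^{n_k}$. We then attach solid tori on which the conjugates of $u_k$ rotate, and prove that the compactification of the result is again $\Sph^3$. Lastly, we conjugate the new action to prepare it for the next filling.

The hard part is to make these actions converge. Before the filling, $u_k$ has an attracting fixed point, and a small perturbation cannot turn such a map into a periodic one. We show that the size of the required perturbation is controlled by the speed at which $u_k$ and its conjugates move points along their invariant lines. We also show that the invariant lines of all elements can be slowed down simultaneously, as much as we like, at a cost comparable to their present speed. A second difficulty is special to dimension three, where a compactification can easily fail to be a manifold. To handle it, we carry through the induction a family of $2$-spheres that never follow a periodic line for long. They provide fundamental domains bounded by disjoint spheres.

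Several ingredients have precedents. Limits of conjugates are the basis of the method of Anosov and Katok \cite{AK}, and shrinking by sliding along tubes goes back to Bing \cite{Bin}. Groves, Manning and Sisto \cite{GMS} recognized boundaries of Dehn fillings as $2$-spheres by approximating them with partial fillings. The group-theoretic consequences of Section \ref{sec:ford} are familiar from small cancellation theory \cite{Ols,Del,DGO}, and the choices in Section \ref{sec:spheres} imitate a strategy in Schmidt's game \cite{Sch}.

Section \ref{sec:prelim} collects background and defines the structure preserved by the induction. Section \ref{sec:slow} slows down the invariant lines; see Theorem \ref{slow}. Section \ref{sec:spheres} moves the spheres off the tubes, and Section \ref{sec:ford} builds fundamental domains from them. Section \ref{sec:fill} carries out the Dehn filling and estimates its size; see Theorem \ref{fill}. We deduce Theorem \ref{main} in Section \ref{sec:limit}.

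\section{Topological and Geometric Preliminaries}\label{sec:prelim}

We fix an odd prime $p$ and a free group $F$ of rank two with symmetric generating set $S=\{s_1^{\pm1},s_2^{\pm1}\}$. The round metric on $\Sph^3$ is denoted $d$, and diameters of subsets of $\Sph^3$ refer to it unless stated otherwise. A family of sets is \textit{null} if, for each $\eta>0$, all but finitely many of its members have diameter less than $\eta$.

\subsection{Topology of the $3$-sphere}

By a \textit{sphere} in $\Sph^3$ we mean a locally flat $2$-sphere, and by a \textit{ball} a closed $3$-ball with locally flat boundary. By the Schoenflies theorem, a sphere bounds a ball on each side. Consequently, two finite systems of disjoint, locally flat, properly embedded discs in a ball with the same boundary circles differ by a homeomorphism that fixes the boundary of the ball.

\begin{theorem}\label{top}
The following hold.
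\begin{enumerate}
\item \textup{(Meyer \cite{Mey})} Collapsing each member of a null family of disjoint balls in $\Sph^3$ to a point yields a $3$-sphere.
\item \textup{(Armentrout \cite{Arm}, Siebenmann \cite{Sie})} Let $\pi\colon X\to Q$ be a continuous surjection between $3$-spheres whose point preimages are contractible ANRs. If $\pi$ is one-to-one over a closed set $Y\subset Q$, then $\pi$ is a uniform limit of homeomorphisms that agree with $\pi$ over $Y$.
\item \textup{(Brown \cite{Bro})} An inverse limit of a sequence of $3$-spheres is a $3$-sphere if each bonding map is a uniform limit of homeomorphisms.
\end{enumerate}
\end{theorem}

Part (2) is the approximation theorem for cell-like maps, applied over $Q\setminus Y$ with an error that tends to zero near $Y$.

\subsection{Spherical actions}

\begin{definition}
A \textit{spherical action} consists of an infinite non-abelian hyperbolic quotient $G$ of $F$, a proper, cocompact, orientation-preserving PL action of $G$ on a connected oriented $3$-manifold $\Omega$, a point $o\in\Omega$ with trivial stabilizer, and an identification of the Gromov compactification $\Omega\cup\partial G$ with $\Sph^3$. Every nontrivial element of finite order is required to have order a power of $p$ and to fix some circle in $\Omega$ pointwise.
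\end{definition}

The translates of a compact subset of $\Omega$ form a null family. Hence, if they all have diameter less than $\eps$, then so do the translates of a small neighborhood of that subset.

By Smith \cite{Smi}, the fixed set of a homeomorphism of $\Sph^3$ of order $p$ is empty or a circle. So $G$ acts freely on $\Omega$ away from a $1$-dimensional \textit{singular set}, and no nontrivial element of finite order fixes a point of $\partial G$. If $v\in G$ has infinite order and fixed points $v^\pm$, then the stabilizer of $\{v^-,v^+\}$ is virtually cyclic and torsion-free, hence infinite cyclic. We call $v$ \textit{primitive} if it generates this group. It also follows that $G$ is non-elementary.

\begin{theorem}[\cite{Ols,Del,Osi}]\label{hyp}
Let $G$ be hyperbolic, and let $u\in G$ be an element of infinite order such that $\gen u$ is a maximal virtually cyclic subgroup. Then $G/\langle\!\langle u^n\rangle\!\rangle$ is hyperbolic for all sufficiently large $n$.
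\end{theorem}

We identify $G$ with the orbit $Go$. We write $|x-y|$ for the word metric of $S$, extended to an invariant pseudometric on $\Omega$ that is bounded on compact sets, and $\|v\|$ for the stable length of $v$. Geodesics are taken in the Cayley graph, with points of $\Omega$ replaced by nearest points of $G$.

\subsection{Heights}

Let $v\in G$ have infinite order. Since $\gen v$ acts freely, properly and cocompactly on $\Sph^3\setminus\{v^\pm\}$, there is a continuous $\theta_v\colon\Sph^3\to[-\infty,\infty]$, finite except at $v^\pm$, with $\theta_v(vx)=\theta_v(x)+1$. For each coset $L=g\gen v$, choose a representative $g$ and put
\[
\theta_L=\theta_v\circ g^{-1},\qquad L^\pm=gv^\pm,\qquad x_L=gv^{\lfloor\theta_L(x)\rfloor}.
\]
We call $\theta_L$ the \textit{height} along $L$. By cocompactness, $x\mapsto x_L$ is the nearest point projection to $L$ up to a bounded error. The standard properties of projections to quasi-geodesics (see \cite{BH,BBF}) therefore give the following, for a constant $C$ depending on $v$.
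\begin{enumerate}[label=(H\arabic*)]
\item The function $\theta_L$ is coarsely Lipschitz on $\Omega$, and is monotone along geodesics up to an error $C$.
\item If $C<|\theta_L(x)-\theta_L(y)|<\infty$, then a geodesic from $x$ to $y$ passes within $C$ of $x_L$ and then of $y_L$, and stays within $C$ of $L$ in between. For $x,y\in G$ we then have, up to a bounded error,
\[
|x-y|=|x-x_L|+\|v\|\,|\theta_L(x)-\theta_L(y)|+|y_L-y|.
\]
\item If a coset $L'$ of an infinite cyclic group $\gen{v'}$ has no endpoint in common with $L$, then $\diam\theta_L(L')$ is bounded in terms of $v$ and $v'$. This applies to distinct cosets of $\gen v$ when $v$ is primitive.
\item If $v$ is primitive and $L\neq L'$ are cosets of $\gen v$, then for every $x\in\Sph^3$, either $\theta_L(x)$ is within $C$ of $\theta_L(L')$, or $\theta_{L'}(x)$ is within $C$ of $\theta_{L'}(L)$.
\end{enumerate}

\begin{definition}
A family $\mathcal Y$ of subsets of $\Sph^3$ is \textit{thin} if, for every $v$ of infinite order, the sets $\theta_L(Y)$, with $Y\in\mathcal Y$ and $L\in G/\gen v$, are subsets of $\R$ of uniformly bounded diameter.
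\end{definition}

\subsection{Systems of lines}

Let $\Pi\subset\Omega$ be a closed invariant $2$-dimensional polyhedron. A sphere $\Sigma$ is \textit{carried by} $\Pi$ if it is the closure of a subset of $\Pi$. By invariance of domain, $\Sigma\cap\Omega$ is then a union of triangles of $\Pi$.

\begin{definition}
Let $\lambda\geq1$ be an integer and $\eps>0$. A \textit{$(\lambda,\eps)$-system} consists of the following data. First, an invariant PL graph $\Theta\subset\Omega$ that misses $Go$ and the singular set, has finite quotient, and has its edges equivariantly parametrized by unit intervals. Second, a polyhedron $\Pi$ as above, which $\Theta$ crosses transversally at interior points of edges and triangles. Third, for each primitive $w\in G$, an edge path $\ell_w\colon\R\to\Theta$ and a sphere $\Sigma_w$ carried by $\Pi$. We require that:
\begin{enumerate}[label=(L\arabic*)]
\item $w\ell_w(t)=\ell_w(t+m_w)$ for some integer $m_w>0$;
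\item $|t-t'|\leq\lambda|\ell_w(t)-\ell_w(t')|+\beta$ for some $\beta$ independent of $w,t,t'$;
\item $\ell_w(t)\in\Sigma_w$ for exactly one $t$;
\item the family $\{\Sigma_w\}$ is thin;
\item every edge of $\Theta$ has diameter less than $\eps$.
\end{enumerate}
\end{definition}

For a path $\alpha\colon I\to\Omega$ satisfying the inequality in (L2), and for $g\in G$, put
\[
P_\alpha(g)=\inf_{t\in I}\bigl(t+\lambda|g-\alpha(t)|\bigr).
\]
The triangle inequality gives, for all $s\in S$ and $t\in I$,
\begin{equation}\label{P}
|P_\alpha(gs)-P_\alpha(g)|\leq\lambda,\qquad |P_\alpha(g)-t|\leq\lambda|g-\alpha(t)|+\beta.
\end{equation}
If $w\alpha(t)=\alpha(t+m)$ for all $t\in\R$, then $P_\alpha(wg)=P_\alpha(g)+m$.

\section{Slowing Down a System of Lines}\label{sec:slow}

A long arc of $\ell_w$ is visible in $\Sph^3$ only where it passes near $o$. Spreading this part over many edges makes all edges short. The point of the next theorem is that the cost of doing so does not depend on $\eps'$.

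\begin{theorem}\label{slow}
Suppose that a spherical action has a $(\lambda,\eps)$-system, and let $\eps'>0$. There is a homeomorphism $h$ of $\Sph^3$, fixing $Go$ pointwise, such that
\begin{enumerate}
\item $d(hsx,shx)\leq(\lambda+1)\eps$ for all $s\in S$ and $x\in\Sph^3$;
\item the action conjugated by $h$ has a $(\lambda,\eps')$-system.
\end{enumerate}
\end{theorem}

\begin{proof}
Since translates of compact sets are null, there are $R>0$ and $0<\sigma<1$ with the following property. A piece of an edge path, of parameter length at most $2$, has diameter less than $\eps'/3$ if it contains a point $x$ with $|x-o|>R$, or if its parameter length is at most $2\sigma$. After increasing $R$ and $\beta$, this property and (L2) hold for all sufficiently small equivariant perturbations of the paths as well. Put $R'=\lambda R+\beta$ and choose an integer $k\geq 2R'/\sigma$.

If $m_w\geq k$, cut a period of $\ell_w$ into edge paths with lengths in $[k,2k)$, and project them to $\Theta/G$. If $m_w<k$, project a period to a closed path. Only finitely many paths arise. Perturb them in $\Omega/G$, keeping the endpoints of the paths of the first kind, so that they become embedded and disjoint except at those endpoints, and cross the same triangles of $\Pi$ as before. Their preimage, subdivided at integer parameters, is a new graph $\Theta'$. Each $\ell_w$ is replaced by a nearby path in $\Theta'$, and (L1)--(L4) hold with the same spheres.

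Choose a lift $\alpha\colon I\to\Omega$ of each new curve, so that $I=[0,k']$ with $k'\geq k$, or $I=\R$. Thicken it to a tube $\tau\colon D^2\times I\to\Omega$. In the first case the tube is pinched at both ends, and in the second it is equivariant under the stabilizer of the line. We take the tubes so thin that their translates have disjoint interiors and miss $Go$, and that every translate of $\tau(D^2\times[j,j+1])$, $j\in\Z$, has diameter less than $\eps$.

For $a\in\R$, let $\mu_a$ be the measure on $I$ with density $1+1/\sigma$ on the \textit{window} $[a-R',a+R']$ and density $1$ elsewhere. If $I=[0,k']$, we first replace $a$ by the nearest point of $[R',k'-R']$. The total mass is then at most $2k'$, and we let $\psi_a$ be the increasing homeomorphism of $I$ that takes Lebesgue measure to a multiple of $\mu_a$. If $I=\R$, let $\psi_a$ be increasing, take Lebesgue measure to $\mu_a$, and fix $a$. In both cases,
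\[
|\psi_a(t)-\psi_b(t)|\leq|a-b|,\qquad \mu_a\bigl(\psi_a[j,j+1]\bigr)\leq2.
\]
For finite $I$, the first inequality holds because $\mu_b$ is obtained by moving mass of $\mu_a$ a distance at most $|a-b|$. For $I=\R$, it holds because $\psi_a(t)=a+\psi_0(t-a)$ and $0<\psi_0'\leq1$.

Let $h$ be the identity outside the translates of the tubes, and put
\[
h\bigl(g\tau(z,t)\bigr)=g\tau\bigl(z,\,|z|t+(1-|z|)\psi_a(t)\bigr),\qquad a=P_\alpha(g^{-1}).
\]
This is well defined when $I=\R$ because $P_\alpha$ is equivariant. It is a homeomorphism of $\Omega$ of bounded displacement, so it extends by the identity to $\partial G$. If $x=g\tau(z,t)$, then $hsx$ and $shx$ lie on the curve $sg\tau(z,\cdot)$, at parameters that differ by at most $\lambda$ by \eqref{P}. This proves (1).

The image under $h$ of an edge of $\Theta'$ is $g\alpha(J)$, where $J=\psi_a[j,j+1]$. The interval $J$ has length at most $2$, and meets the window in an interval of length at most $2\sigma$. By \eqref{P}, we have $|g\alpha(t)-o|>R$ outside the window. So $g\alpha(J)$ is a union of at most three arcs of diameter less than $\eps'/3$, which proves (2).
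\end{proof}

\section{Spheres Avoiding a Family of Tubes}\label{sec:spheres}

In this section and the next two, we fix a spherical action with a $(\lambda,\eps)$-system and a primitive element $u$. Let $m=m_u$ and $\cC=G/\gen u$, with chosen representatives $g_c$. The \textit{width} of $Y\subset\Sph^3$ is the $G$-invariant quantity
\[
\wid Y=\sup_{c\in\cC}\diam\theta_c(Y).
\]

Perturb the image of $\ell_u$ in $\Omega/G$ to an embedded closed curve disjoint from $\Theta/G$, and thicken it. This gives a PL embedding $\tau\colon D^2\times\R\to\Omega$ with $u\tau(z,t)=\tau(z,t+m)$, where we regard $D^2$ and its concentric circles as polygonal. Let $V_c$ be the closure in $\Sph^3$ of $g_c\tau(D^2\times\R)$, and let $T_c\subset V_c$ be the concentric tube of half the radius. We may assume the following.
\begin{itemize}
\item The $V_c$ are pairwise disjoint, and miss $\Theta$, $Go$ and the singular set.
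\item Every translate of $\tau(D^2\times[j,j+1])$, $j\in\Z$, has diameter less than $\eps$.
\item The polyhedron $\Pi$ meets the $V_c$ in meridian discs, and $\Sigma_u$ meets $V_{\gen u}$ in exactly one of them.
\end{itemize}
Enlarging $C$, we may use $V_c$ in place of $c$ in (H3) and (H4). By (H2), for each $x\in\Omega$ the sets
\begin{equation}\label{W}
W_c(x)=V_c\cup\{y:|\theta_c(y)-\theta_c(x)|>C\},\qquad c\in\cC,
\end{equation}
form a null family that is locally finite in $\Omega$.

\begin{theorem}\label{socks}
There are a constant $C_1$ and an invariant polyhedron $\Pi^*$, obtained from $\Pi$ by adding finitely many concentric cylinders in each $V_c\setminus T_c$, with the following properties.
\begin{enumerate}
\item Some sphere $\Sigma^*$ carried by $\Pi^*$ has finite width, meets $T_{\gen u}$ in one meridian disc, and misses every other $T_c$.
\item If $\wid\ell_w<\infty$, then some sphere $\Sigma_w^*$ carried by $\Pi^*$ misses every $T_c$, is met by $\ell_w$ exactly once, at a point $x_w$, and satisfies $\wid(\Sigma_w^*\cup\ell_w)\leq\wid\ell_w+C_1$.
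\item For each $y\in\Sigma_w^*\cap\Omega$ there are $y_1,y_2\in\Sigma_w^*\cap\Omega$ with $\wid\{x_w,y_1\}\leq C_1$, $|y_1-y_2|\leq C_1(1+\wid\ell_w)$ and $\wid\{y_2,y\}\leq C_1$.
\item For each $B$, the family $\{\Sigma_w^*:\wid\ell_w\leq B\}$ is thin.
\end{enumerate}
\end{theorem}

Wherever a sphere crosses a tube, we pull it over one end of that tube. This creates new crossings, which we treat in the same way. Each time there is a choice of how far to pull, and we use it to obtain thinness.

\begin{proof}
For (1), put $\Sigma=Y=\Sigma_u$ and choose $x\in\Sigma\cap\Omega$. For the other parts, put $\Sigma=\Sigma_w$ and $Y=\Sigma\cup\ell_w$, and let $x=x_w$ be the point where $\ell_w$ meets $\Sigma$. Let $K$ be a large multiple of $6$. In this proof, $\approx$ means equality up to an error bounded independently of $w$ and $K$, and $K$ is chosen much larger than these errors.

By (L4), each $\theta_c$ is constant up to such an error on every translate of every $\Sigma_w$. In particular, there is $J$ such that each of these spheres meets each tube in at most $J$ discs. Put $\Sigma_{c,j}=g_cu^j\Sigma_u$, and let $E_{c,j}$ be the ball that it bounds and that contains $c^+$. Up to a bounded error, $\theta_c\geq j$ on $E_{c,j}$ and $\theta_c\leq j$ off its interior. From (H3) and (H4) we get:
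\begin{itemize}
\item[$(*)$] Let a translate $\Sigma'$ of some $\Sigma_w$ meet both $V_c$ and $V_{c'}$, where $c\neq c'$. If $y\in V_c$ or $\theta_c(y)\geq\sup\theta_c(\Sigma')+K/4$, then $y\notin V_{c'}$ and $\theta_{c'}(y)\approx\theta_{c'}(\Sigma')$.
\end{itemize}

\smallskip\noindent\textit{Step 1: one move.}
Fix radii $1>\rho_1>\dots>\rho_J>1/2$. The corresponding cylinders define $\Pi^*$. Suppose that $\Sigma'$ crosses $V_c$ at parameters $t_1>\dots>t_k$. Given an integer $b\geq\sup\theta_c(\Sigma')$ and a \textit{type} $e\in\{0,1\}$, put
\[
j_i=b+(i+2Je)K,\qquad 1\leq i\leq k,
\]
and call $j_i-b$ an \textit{offset}. Replace the $i$-th crossing disc by a new disc with the same rim. The new disc runs radially inward to radius $\rho_i$, follows the cylinder of this radius until it reaches $\Sigma_{c,j_i}$, and then covers the part of $\Sigma_{c,j_i}$ outside this cylinder. We call $\Sigma_{c,j_i}\setminus\inte V_c$ its \textit{cap}.

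The new discs are disjoint. Both the old and the new discs are properly embedded in the ball $A_c$ formed by $E_{c,b+K/2}$ and the part of $V_c$ beyond the parameter $t_k-1$. So the move is realized by a homeomorphism supported in $A_c$.

The \textit{slab} of the $i$-th cap is the region between $\Sigma_{c,j_i-K/3}$ and $\Sigma_{c,j_i+K/3}$ outside $\inte V_c$. It is a ball, because its complement consists of two balls joined by a tube. For the same reason, the cap cuts it into two balls. The slabs are disjoint and lie in $A_c$.

\smallskip\noindent\textit{Step 2: iteration.}
In generation $1$, apply the move to $\Sigma$ at every tube that it meets, with $b=\lceil\sup\theta_c(Y)\rceil$ and $e=0$. In case (1) we omit the tube $V_{\gen u}$. In generation $l+1$, take each cap of generation $l$, let $\Sigma'$ be the sphere $\Sigma_{c,j}$ containing it, and apply the move at every tube $V_{c'}\neq V_c$ that $\Sigma'$ meets, with $b=\lceil\sup\theta_{c'}(\Sigma')\rceil$. The types are chosen in Step 4.

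By $(*)$, the balls $A_c$ of each generation are disjoint. Those of generation $1$ miss $\ell_w$, or $V_{\gen u}$ in case (1). Those arising from a cap lie, together with their entire tubes, in a compact subset of the interior of its slab. In particular, each $c$ is used at most once.

Whenever a move is applied to $\Sigma'$ at $c$, we have $\theta_c(x)\approx\theta_c(\Sigma')$. This is clear in generation $1$. If it holds at $c$, and the cap in $\Sigma_{c,j}$ meets $V_{c'}$, then $\theta_c(V_{c'})\approx j$ is far from $\theta_c(x)$. So (H4) gives $\theta_{c'}(x)\approx\theta_{c'}(V_c)\approx\theta_{c'}(\Sigma_{c,j})$, and the errors do not accumulate. Hence $A_c\subset W_c(x)$, and the balls $A_c$ are null and locally finite in $\Omega$.

Let $h_l$ be a homeomorphism realizing the moves of generation $l$, and put $H_l=h_l\cdots h_1$. We may compose $h_l$ with homeomorphisms that are supported in the slabs and preserve the caps. In this way we arrange that each ball of generation $l+1$ has $H_l$-preimage of diameter less than $1/l$. The $H_l$ converge uniformly to a map $H$, because the balls are nested and null. Two distinct points are, for large $l$, not sent by $H_l$ into the same ball of generation $l+1$. Later moves preserve each of these balls and fix their complement, so $H$ is injective, and hence a homeomorphism.

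We take $H(\Sigma)$ as the required sphere. Its part in $\Omega$ lies in $\Pi^*$ and misses the tubes $T_c$, apart from the omitted one. This part is dense in $H(\Sigma)$, since each ball $A_c$ contains a rim that lies in it. The intersection with $\ell_w$ has not changed.

\smallskip\noindent\textit{Step 3: heights.}
Let $y\in H(\Sigma)\cap\Omega$ lie on $\Sigma$ or on a cap. It is reached through a chain
\[
\Sigma=\Sigma_0,\ V_{c_1},\ \Sigma_1,\ \dots,\ V_{c_l},\ \Sigma_l\ni y,
\]
where $\Sigma_i$ contains a cap of generation $i$ and consecutive terms meet. We claim that
\begin{equation}\label{chain}
\theta_{c_i}(y)\approx\theta_{c_i}(\Sigma_i)\ \text{ for }1\leq i\leq l,\qquad \theta_c(y)\approx\theta_c(x)\ \text{ for all other }c.
\end{equation}
The first assertion follows from $(*)$. It shows that $\theta_{c_i}(x)$ and $\theta_{c_i}(y)$ are far apart, so for any other $c$, one of them is far from $\theta_{c_i}(V_c)$. By (H4), we get $\theta_c(V_{c_i})\approx\theta_c(x)$ or $\theta_c(V_{c_i})\approx\theta_c(y)$. Consecutive terms of $\theta_c(x),\theta_c(V_{c_1}),\dots,\theta_c(V_{c_l}),\theta_c(y)$ are approximately equal, and the second assertion follows.

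The remaining points of $H(\Sigma)\cap\Omega$ lie in a tube, between a crossing disc and a cap. So \eqref{chain} gives the width bounds in (1) and (2), and these show that the sphere also misses the endpoints of the tubes. For (3), take $y_1$ and $y_2$ on the rims of the first crossing disc and the first cap of the chain. If $y$ lies before the first cap, take $y_2=y$, and if $y\in\Sigma$, take $y_1=y$ as well.

\smallskip\noindent\textit{Step 4: thinness.}
It suffices to test thinness on primitive elements $v$, and the width bound deals with the conjugates of $u^{\pm1}$. List the other primitive elements as $v_1,v_2,\dots$, in such a way that each one recurs with bounded gaps. For such a $v$ and $L\in G/\gen v$, put $a_c(L)=\theta_c(L^+)-\theta_c(L^-)$. Let $D_v$ be a large constant, and say that $L$ \textit{leads into} $c$ if
\[
a_c(L)\geq K/2\quad\text{and}\quad\inf\theta_L(V_c)\geq\theta_L(x)+D_v.
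\]
The first condition and (H2) imply that $L$ passes within a bounded distance of $c$. The second then implies that a terminal segment of the geodesic $[x,x_c]$ stays within a bounded distance of $L$. These bounds depend on $v$ but not on $D_v$, while the length of the segment tends to infinity with $D_v$. By (H3), for large $D_v$ at most one coset of $\gen v$ leads into a given $c$.

Offsets of different types differ by at least $2K$. For a move of generation $l\geq2$ at $c$, if a coset $L$ of $\gen{v_l}$ leads into $c$, choose the type so that every offset differs from $a_c(L)$ by at least $K$. Otherwise take $e=0$.

Now let $L\in G/\gen v$, and suppose that $\theta_L(y)-\theta_L(x)$ is very large, for $y$ as in Step 3. By (L4) and (H3), $\theta_L$ varies by a bounded amount on each term of the chain. So there is $i\geq2$ with $v_i=v$ and
\[
\theta_L(V_{c_i})\subset[\theta_L(x)+D_v,\ \theta_L(y)-D_v].
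\]
For large $D_v$, (H1) shows that the rays $[x,L^-)$ and $[y,L^+)$ stay far from $c_i$. By (H2) for $u$,
\[
a_{c_i}(L)\approx\theta_{c_i}(y)-\theta_{c_i}(x),
\]
with an error independent of $v$. By \eqref{chain}, the right side is approximately an offset of the move at $c_i$. Then $L$ leads into $c_i$, contrary to the choice of type. Thus $\theta_L(y)-\theta_L(x)$ is bounded above in terms of $v$. Applying this to $v^{-1}$ gives a lower bound, and (H3) covers the points in tubes. This proves (4).
\end{proof}

\section{Fundamental Domains for the Normal Closure of a Power}\label{sec:ford}

Let $n$ be a large power of $p$, and put
\[
N=\langle\!\langle u^n\rangle\!\rangle,\qquad G'=G/N,\qquad r_c=g_cu^ng_c^{-1},\qquad \Omega^\circ=\Omega\setminus\textstyle\bigcup_c\inte T_c.
\]
We write $\bar g$ for the image of $g$ in $G'$. From now on, $O(1)$ and $\approx$ refer to errors bounded independently of $n$.

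Put $\Sigma^*_{c,j}=g_cu^j\Sigma^*$, and call the disc $\Sigma^*_{c,j}\setminus\inte T_c$ a \textit{page}. For $j$ well below $j'$, let $B_c(j,j')$ be the ball formed by $T_c$, the side of $\Sigma^*_{c,j}$ containing $c^-$, and the side of $\Sigma^*_{c,j'}$ containing $c^+$. Its boundary consists of two pages and an annulus in $\partial T_c$. Fix a large $K_0$ independent of $n$. Given $x\in\inte\Omega^\circ$, call this ball \textit{admissible} if $j+K_0\leq\theta_c(x)\leq j'-K_0$. It then lies in $W_c(x)$ and misses $x$.

\begin{lemma}\label{nested}
Admissible balls for distinct cosets $c,c'$ are disjoint, or one lies in the interior of the other.
\end{lemma}

\begin{proof}
Both balls miss $x$, so it suffices to show that their boundaries are disjoint. Pages of $c$ miss $T_{c'}$, and vice versa. Suppose that a boundary page of one ball meets a boundary page of the other. Pages have bounded width and touch their own tubes. So $\theta_c(T_{c'})$ is far from $\theta_c(x)$, and $\theta_{c'}(T_c)$ is far from $\theta_{c'}(x)$. This contradicts (H4).
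\end{proof}

A \textit{Ford domain} based at $x$ is a set
\[
D=\Sph^3\setminus\bigcup_{c\in\cC}\inte B_c,\qquad\text{where each }B_c=B_c(j_c,j_c+n)\text{ is admissible}.
\]
The $B_c$ are null, so each lies in a maximal one. We call $c$ \textit{maximal} if $B_c$ is.

\begin{lemma}\label{ford}
The $N$-translates of $D\cap\Omega$ cover $\Omega^\circ$. For $1\neq\nu\in N$, the set $D\cap\nu D$ is empty unless $\nu=r_c^{\pm1}$ with $c$ maximal, in which case it is a page of $\partial B_c$. Each $N$-orbit in $\cC$ contains exactly one maximal coset $c$, and the stabilizer of $c$ in $N$ is $\gen{r_c}$.
\end{lemma}

\begin{proof}
Let $N_0$ be generated by the $r_c$ with $c$ maximal. The element $r_c$ maps the closed side of $\Sigma^*_{c,j_c}$ containing $c^+$ onto the corresponding side of $\Sigma^*_{c,j_c+n}$. The end balls of the maximal $B_c$ are pairwise disjoint. So ping-pong shows that a reduced word of length at least two in these generators maps $D$ into the interior of an end ball. This proves the second assertion for $N_0$.

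The union of the $N_0$-translates of $D\cap\Omega$ is open in $\Omega^\circ$, because every boundary page has a translate of $D$ on each side. The $N_0$-translates of the boundary pages are pairwise equal or disjoint, and they meet $\Omega$ in unions of triangles of $\Pi^*\cap\Omega^\circ$. Hence they are locally finite in $\Omega$, and so are the translates of $D$. The union is therefore also closed, and it equals the connected set $\Omega^\circ$.

It follows that every coset is $N_0$-equivalent to a maximal one, so $N_0=N$. For maximal $c$, the $\gen{r_c}$-translates of the annulus $D\cap T_c$ cover $\Omega\cap\partial T_c$. Together with the second assertion, this gives the last one.
\end{proof}

A subset of $\inte\Omega^\circ$ of width at most $n-2K_0-1$ misses all the balls $B_c$ of a suitable Ford domain. Lemma \ref{ford} therefore gives
\begin{equation}\label{green}
\wid\{y,\nu y\}\geq n-O(1)\qquad\text{for }y\in\Omega^\circ\text{ and }1\neq\nu\in N.
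\end{equation}

\begin{lemma}\label{qi}
If a geodesic segment $[x,y]$ in $G$ has width at most $0.9n$, then $|x-y|\leq10|\bar x-\bar y|$.
\end{lemma}

\begin{proof}
We use induction on $|x-y|$. Choose $z\in Ny$ with $|x-z|=|\bar x-\bar y|$. We may assume $z\neq y$, so that $|\theta_c(y)-\theta_c(z)|\geq n-O(1)$ for some $c$, by \eqref{green}. Put $a=|\theta_c(y)-\theta_c(x)|\leq0.9n$ and $b=|\theta_c(z)-\theta_c(x)|$. We have $b\leq n/2+O(1)$, since otherwise one of $r_c^{\pm1}z$ would be closer to $x$ by (H2). So $\theta_c(y)$ and $\theta_c(z)$ lie on opposite sides of $\theta_c(x)$, and $a+b\geq n-O(1)$.

Let $x'$ be a vertex of $[x,y]$ near $y_c$. One of $r_c^{\pm1}z$ has height within $a+b-n+O(1)$ of $\theta_c(y)$. By (H2),
\begin{align*}
|\bar x'-\bar y|&\leq\|u\|(a+b-n)+|z_c-z|+O(1),\\
|\bar x-\bar y|&=|x-x_c|+\|u\|b+|z_c-z|+O(1).
\end{align*}
Since $|x-x'|\leq|x-x_c|+0.9n\|u\|+O(1)$, for large $n$ we obtain
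\[
|\bar x-\bar y|-|\bar x'-\bar y|\geq|x-x_c|+0.1n\|u\|-O(1)\geq|x-x'|/10.
\]
Now apply the induction hypothesis to the subsegment $[x',y]$.
\end{proof}

\begin{lemma}\label{lift}
Every element of $G'$ is the image of some $w\in G$ that has finite order, or is conjugate into $\gen u$, or has infinite order and satisfies $\wid\{w^-,w^+\}\leq0.55n$. In the last case $\bar w$ has infinite order.
\end{lemma}

\begin{proof}
Choose a lift $w$ whose stable length is within $1/2$ of the infimum over all lifts. Suppose that the first two cases do not occur, so that $w$ fixes no coset in $\cC$. Suppose also that $a=|\theta_c(w^+)-\theta_c(w^-)|>0.55n$ for some $c$.

A geodesic line from $w^-$ to $w^+$ runs near $c$ along a segment of length $\|u\|a+O(1)$, starting at some vertex $x$. Up to an error depending only on $G$, the element $w$ shifts this line by $\|w\|$. The shifted segment runs near $wc\neq c$, so (H3) gives $\|w\|\geq\|u\|a-O(1)$. Thus $|\theta_c(wx)-\theta_c(x)|\approx a$. By (H2), for one choice of sign,
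\[
\|r_c^{\pm1}w\|\leq|x-r_c^{\pm1}wx|\leq\|w\|-0.1n\|u\|+O(1),
\]
contrary to the choice of $w$. The last assertion follows from Lemma \ref{qi}.
\end{proof}

\section{Dehn Filling of a Spherical Action}\label{sec:fill}

We now show that $G'$ has a spherical action close to that of $G$.

\begin{theorem}\label{fill}
There is an absolute constant $\kappa$ with the following property. Suppose that a spherical action of $G$ has a $(\lambda,\eps)$-system. Let $u\in G$ be primitive and $Y_0\subset G$ finite. Then for every sufficiently large power $n$ of $p$, the group $G'=G/\langle\!\langle u^n\rangle\!\rangle$ has a spherical action, with base point $o'$, such that
\begin{enumerate}
\item $d(\bar sy,sy)\leq\kappa\lambda\eps$ for all $s\in S$ and $y\in\Sph^3$;
\item $\bar go'=go$ for all $g\in Y_0$;
\item the new action has a $(10\lambda,\kappa\eps)$-system.
\end{enumerate}
\end{theorem}

\subsection{The filled manifold}

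By Lemma \ref{ford}, $\Omega^\circ/N$ is a manifold whose boundary components are tori $\Sph^1\times\R/nm\Z$, where the first factor is the meridian of a tube. Attach to each a solid torus $U_c=\Sph^1\times\Delta$, where $\Delta$ is a regular polygon with boundary $\R/nm\Z$. Call the result $\Omega'$, let $q\colon\Omega^\circ\to\Omega'$ be the natural map, and put $o'=q(o)$. The action of $G'$ extends to $\Omega'$, with the stabilizer of $U_c$ rotating $\Delta$. It is proper and cocompact, and $o'$ has trivial stabilizer.

The group $G'$ is hyperbolic by Theorem \ref{hyp}. For large $n$ it is non-abelian by \eqref{green}. It is infinite, since $G$ has an element of infinite order not conjugate into $\gen u$, and Lemma \ref{qi} applies to its axis. By Lemma \ref{lift}, a nontrivial element of finite order in $G'$ comes from an element of finite order in $G$ or from a conjugate of $\gen u$. So its order is a power of $p$, and it fixes either the image of a singular circle of $\Omega$ or the core of some $U_c$. It remains to study the compactification $\overline{\Omega'}=\Omega'\cup\partial G'$.

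Call a Ford domain $D$ based at $x$ \textit{balanced} if $|\theta_c(y)-\theta_c(x)|\leq0.86n$ for all $y\in D$ and all $c$. By Lemma \ref{qi}, geodesics from $x$ to points of $D$ then project to uniform quasi-geodesics in $G'$. Hence $q$ extends continuously to $D$, sending $D\cap\partial G$ into $\partial G'$. By compactness, $q(D)$ is the complement of the open solid tori in $\overline{\Omega'}$.

\begin{lemma}\label{fibres}
If $D$ is balanced, the only identifications made by $q|_D$ are those of the two pages of each maximal $B_c$ under $r_c$.
\end{lemma}

\begin{proof}
In $\Omega$ this is Lemma \ref{ford}. Let $\xi\neq\eta$ in $D\cap\partial G$ have the same image. By Lemma \ref{qi}, after possibly exchanging them, $\theta_c(\eta)-\theta_c(\xi)>0.89n$ for some $c$. Both heights then differ from $\theta_c(x)$ by at least $0.03n$. Put $\eta'=r_c^{-1}\eta$. Then $|\theta_c(\xi)-\theta_c(\eta')|\leq0.11n$, and $\xi,\eta'$ lie on opposite closed sides of $\Sigma^*_{c,j_c}$.

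Let $c'\neq c$ and choose $b\in\theta_{c'}(T_c)$. If $\theta_{c'}(x)\approx b$, then $|\theta_{c'}(\xi)-b|\leq0.86n+O(1)$ because $D$ is balanced. Otherwise, (H4) gives $\theta_c(x)\approx\theta_c(T_{c'})$, and then (H4) applied to $\xi$ gives $\theta_{c'}(\xi)\approx b$. So the bound holds in both cases. It holds for $\eta$ in the same way, and for $\eta'$ because $r_c$ preserves $T_c$.

The sphere $\Sigma^*_{c,j_c}$ misses the ball $B_{c'}(\lfloor b-K_0\rfloor,\lceil b+K_0\rceil)$. This ball therefore cannot contain both $\xi$ and $\eta'$, so one of them has $\theta_{c'}\approx b$. We conclude that $\wid\{\xi,\eta'\}\leq0.87n$. If $\xi\neq\eta'$, a geodesic between them projects to a quasi-geodesic with endpoints $q(\xi)$ and $q(\eta)$, which is impossible. So $\xi=\eta'$ lies on a page of $\partial B_c$, and $c$ is maximal because $\xi\in D$.
\end{proof}

Let $D$ be balanced, and let $I$ be a finite set of maximal cosets. Form $M_I$ from $\Sph^3$ as follows: for each $c\in I$, remove $\inte B_c$, glue its two pages by $r_c$, and attach $U_c$. For a single $c$, the result is a union of two solid tori whose meridians cross once. So each operation is a connected sum with $\Sph^3$, and $M_I$ is a $3$-sphere. Let $Q_I$ be obtained from $M_I$ by collapsing each remaining maximal ball to a point. It is a $3$-sphere by Theorem \ref{top}(1).

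For maximal $c$, put $Z_c=U_c\cup q(\partial B_c)$. This is a solid torus with a disc attached along a longitude, hence a contractible ANR. The $Z_c$ are disjoint and form a null family. By Lemma \ref{fibres}, collapsing those with $c\notin I$ turns $\overline{\Omega'}$ into $Q_I$. We thus have maps
\[
\overline{\Omega'}\xrightarrow{\ \pi'\ }Q_I\xleftarrow{\ \pi\ }M_I.
\]

\begin{lemma}\label{sphere}
The space $\overline{\Omega'}$ is a $3$-sphere. If a closed set $Y\subset D$ misses all the $B_c$, then there are homeomorphisms $f_1\colon\overline{\Omega'}\to M_I$ with $f_1q=\mathrm{id}$ on $Y$ and with $\pi f_1$ arbitrarily close to $\pi'$.
\end{lemma}

\begin{proof}
As $I$ exhausts the maximal cosets, $\overline{\Omega'}$ is the inverse limit of the $Q_I$. The nondegenerate point preimages of the bonding maps are sets $Z_c$. So parts (2) and (3) of Theorem \ref{top} give the first assertion. For the second, apply part (2) to $\pi$ and to $\pi'$.
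\end{proof}

\subsection{Comparison of the two actions}

Only finitely many tubes are large enough to matter. For each of these, we place the new solid torus and the region at large heights inside a small neighborhood of the old tube. An orbit of the rotation can then travel from $c^+$ back to $c^-$ along $T_c$. This differs little from the old motion in the opposite direction, since both are slow.

\begin{proof}[Proof of Theorem \ref{fill}]
Put $d_S(y,y')=\max\{d(sy,sy'):s\in S\cup\{1\}\}$. We write $y\sim y'$ if $d_S(y,y')$ is at most an absolute constant times $\eps$. The constants in $O(\eps)$ and $O(\lambda\eps)$ are also absolute. Let $W_c=W_c(o)$ be as in \eqref{W}, and let $I$ be the finite set of cosets for which $W_c$ has $d_S$-diameter at least $\eps$. Put $a_c(y)=\theta_c(y)-\theta_c(o)$, so that $a_{sc}(sy)\approx a_c(y)$ for $s\in S$.

Parametrize $V_c$ by $\tau_c(z,t)=g_c\tau(z,t+P_{\ell_u}(g_c^{-1}))$. This does not depend on the representative $g_c$. By \eqref{P}, for $s\in S$,
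\begin{equation}\label{shift}
s\tau_c(z,t)=\tau_{sc}(z,t+\delta)\quad\text{for some }\delta=\delta(s,c)\text{ with }|\delta|\leq\lambda.
\end{equation}
Put $\gamma_c(t)=\tau_c(0,t)$. Choose an integer $R\geq 1$ such that, for $c\in I$, all points $\tau_c(z,t)$ with $\pm t\geq R$ are within $\eps$ of $c^\pm$ in the metric $d_S$.

Let $D$ be the Ford domain based at $o$ with $j_c=\lfloor\theta_c(o)-n/2\rfloor$. For $c\in I$, let $\widehat B_c=B_c(j,j')$, where $j\approx\theta_c(o)-0.1n$ and $j'\approx\theta_c(o)+0.1n$. Since $I$ is finite, (H3), (H4) and Lemma \ref{nested} give the following for large $n$.
\begin{itemize}
\item All cosets in $I\cup SI$ are maximal, and each point $y$ has $|a_c(y)|\geq0.05n$ for at most one of them.
\item The balls $\widehat B_c$ are disjoint, and $Y_0$ misses them and all the $B_c$.
\item If $c\in I$ and $\pm a_c(y)\geq0.05n$, then $y\sim\gamma_c(\pm R)$.
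\end{itemize}

\smallskip\noindent\textit{Step 1: the identification with $\Sph^3$.}
Fix $c\in I$. In $M_I$, the sphere $\partial\widehat B_c$ bounds a ball $B_c'$ containing $U_c$. Use the parameter of $\tau_c$ on $\partial\Delta$. For $i=\pm1,\dots,\pm R$, choose a page of $c$ on which
\[
a_c\approx\operatorname{sign}(i)\,\bigl(0.3n-0.1n|i|/R\bigr),
\]
and let $t_i$ be the parameter of its rim. Let $\alpha_i\subset\Delta$ be the arc that runs radially from the boundary point $i$ to the concentric polygon of relative radius $|i|/(R+1)$, follows it through the parameters between $i$ and $t_i$, and returns radially to $t_i$. The annulus $\Sph^1\times\alpha_i$ and the chosen page form a disc. These $2R$ discs are disjoint and properly embedded in $B'_c$, and they have the same boundaries as the meridian discs of $T_c$ at the parameters $i$.

Hence there is a homeomorphism $f_2\colon M_I\to\Sph^3$ that is the identity outside the balls $B'_c$, maps $B'_c$ onto $\widehat B_c$, and takes these discs to those meridian discs. Define the \textit{index} $\iota\in[-R,R]$ of a point of $B'_c$ as the signed number of discs separating it from the core of $U_c$. A point $y$ of index $\iota$ satisfies $f_2(y)\sim\gamma_c(\iota)$.

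By Lemma \ref{nested}, a maximal ball $B_{c'}$ with $c'\notin I$ misses all the spheres $\partial\widehat B_c$ and all the discs. So either $f_2$ is the identity on it, or the index is constant on it. In both cases $f_2(B_{c'})$ has $d_S$-diameter $O(\eps)$. Apply Lemma \ref{sphere} with $Y=Y_0$, and identify $\overline{\Omega'}$ with $\Sph^3$ by $f=f_2f_1$. Then (2) holds. If $\pi f_1$ is close enough to $\pi'$, compactness gives
\begin{equation}\label{near}
f(z)\sim f_2(y)\qquad\text{whenever }\pi'(z)=\pi(y).
\end{equation}

\smallskip\noindent\textit{Step 2: a formula for $fq$.}
Let $\varphi$ be the odd function that equals $R$ on $(0,0.2n]$, is affine on $[0.2n,0.3n]$, and vanishes on $[0.3n,\infty)$. On the set $X=\{y\in\Omega^\circ:|a_c(y)|\leq0.6n\text{ for all }c\}$, define
\[
\Phi(y)=\begin{cases}\gamma_c(\varphi(a_c(y)))&\text{if }c\in I\text{ and }|a_c(y)|\geq0.1n,\\ y&\text{if there is no such }c.\end{cases}
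\]
The two formulas agree up to $\sim$ when $0.05n\leq|a_c(y)|\leq0.2n$, and $|\varphi'|\leq10R/n$ away from $0$. Thus, for $y,y'\in X$,
\begin{equation}\label{cont}
\Phi(y)\sim\Phi(y')\qquad\text{if }y\sim y'\text{ and }a_c(y)\approx a_c(y')\text{ for all }c\in I.
\end{equation}
We claim that
\begin{equation}\label{model}
fq(y)\sim\Phi(y)\qquad\text{for all }y\in X.
\end{equation}
For $y\in D$ this follows from \eqref{near}, since the index of a point in an end ball of $\widehat B_c$ differs from $\varphi(a_c(y))$ by at most $2$. For $y\notin D$, choose $y'\in D\cap Ny$. By \eqref{green}, some $c$ has $|a_c(y)|,|a_c(y')|\geq0.39n$. If $c\in I$, then $\Phi(y)=\Phi(y')=\gamma_c(0)$. If $c\notin I$, then $y,y'\in W_c$, so $y\sim y'$. In this case, for $c'\in I$ we have $\theta_c(T_{c'})\approx\theta_c(o)$, so (H4) gives $a_{c'}(y)\approx a_{c'}(y')$. Now \eqref{cont} proves the claim.

\smallskip\noindent\textit{Step 3: proof of (1).}
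Fix $s\in S$. We must show that $d(f\bar sz,sfz)=O(\lambda\eps)$, and it suffices to do so for $z\in\Omega'$.

First let $z=q(y)$ with $y\in D\cap\Omega$. Then $sy\in X$, so by \eqref{model} we need only compare $\Phi(sy)$ with $s\Phi(y)$. They are equal unless $|a_c(y)|\geq0.06n$ for some $c\in I\cup s^{-1}I$, and such a $c$ is unique. If both $c$ and $sc$ lie in $I$, the estimate follows from \eqref{shift}. Otherwise, both points lie in $\{sy\}\cup T_{sc}\subset sW_c\cap W_{sc}$, and one of $sW_c$ and $W_{sc}$ has diameter less than $\eps$.

Next let $z\in U_c$ with $c$ maximal. Suppose that $c,sc\in I$. By \eqref{shift}, $\bar s\colon U_c\to U_{sc}$ shifts the parameter around $\Delta$ by at most $\lambda$ and preserves the radius. The parameters $t_i$ for $c$ and for $sc$ differ by $O(1)$, while consecutive ones are about $0.1nm/R$ apart. So the indices of $z$ and $\bar sz$ differ by at most $\lambda+3$, and the estimate follows from \eqref{near} and \eqref{shift}.

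In the other cases, we check that $sf(U_c)$ and $f(\bar sU_c)$ have diameter $O(\eps)$. The estimate then follows from the one on $\partial U_c$. Write $\bar sU_c=U_{c'}$ with $c'$ maximal. If neither $c$ nor $c'$ lies in $I$, use \eqref{near}. If one of them does, then $c'=sc$, because all cosets in $SI$ are maximal. For the coset outside $I$ we use \eqref{near} again. For the coset in $I$ we use the inclusion $s\widehat B_c\subset W_{sc}$ if $c\in I$, and $\widehat B_{sc}\subset sW_c$ if $sc\in I$.

\smallskip\noindent\textit{Step 4: the new system.}
Put $\Theta'=q(\Theta)$ and $\Pi'=q(\Pi^*\cap\Omega^\circ)$. Every edge of $\Theta'$ has a lift that meets $D$, and this lift lies in $X$. By \eqref{cont} and \eqref{model}, the image of the edge under $f$ has diameter $O(\eps)$. This is (L5).

By Lemma \ref{lift}, each primitive element of $G'$ has a lift $w$ with $\wid\{w^-,w^+\}\leq0.55n$. This lift is not a proper power, so it is primitive. The paths $\ell_w$ are uniform quasi-geodesics, so $\wid\ell_w\leq0.6n$. Define
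\[
\ell_{\bar w}=q\circ\ell_w,\qquad\Sigma_{\bar w}=\overline{q(\Sigma_w^*\cap\Omega)}.
\]
Then (L1) is clear, and Lemma \ref{qi} gives (L2) with constant $10\lambda$. The closure $Y$ of $\Sigma_w^*\cup\ell_w$ has width at most $0.7n$ and misses the tubes $T_c$. So it misses all the balls of some balanced Ford domain based at $x_w$. Lemma \ref{sphere}, for this domain and the empty set of cosets, shows that $q|_Y$ extends to a homeomorphism $\Sph^3\to\overline{\Omega'}$. Hence $\Sigma_{\bar w}$ is a sphere carried by $\Pi'$, and (L3) holds.

It remains to prove (L4). By parts (3) and (4) of Theorem \ref{socks}, it suffices to show that a thin family of geodesic segments of $G$, each of width at most $0.1n$, has thin image in $G'$. In this paragraph, bounds may depend on $n$.

Suppose that thinness of the image fails for some $v\in G'$. The images are uniform quasi-geodesics, so the segments have arbitrarily long subsegments $\omega$ whose images lie within a fixed distance of cosets $g\gen v$. Each vertex $z$ of $\omega$ then satisfies $\bar z\in g\gen ve$, with $e$ in a fixed finite set. Choose distinct vertices $z_1,z_2$ at bounded distance with the same $e$, and put $h=z_2z_1^{-1}$. By Lemma \ref{qi}, $\bar z_1\neq\bar z_2$, so $\bar h=gv^kg^{-1}$ with $k\neq0$ bounded. Hence $h$ has infinite order, and $|\bar z-\bar h\bar z|$ is bounded for $z\in\omega$. Moreover,
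\[
\wid\{z,hz\}\leq\wid\{z,z_2\}+\wid\{hz_1,hz\}\leq0.2n,
\]
so $|z-hz|$ is bounded by Lemma \ref{qi}. The element $h_0=z_1^{-1}z_2=z_1^{-1}hz_1$ ranges over a finite set, and $\gen{h_0}$ has finite index in its centralizer. Thus $\omega$ lies within a bounded distance of $z_1\gen{h_0}$. Since $\omega$ is arbitrarily long, this contradicts thinness in $G$.
\end{proof}

\section{Faithful Action of an Infinite \texorpdfstring{$p$}{p}-Group on \texorpdfstring{$\Sph^3$}{S3}}\label{sec:limit}

We now alternate Theorems \ref{fill} and \ref{slow}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G_0=F$ act on $\Sph^3$ as a classical Schottky group pairing four disjoint round balls, with domain of discontinuity $\Omega$. Let $\Pi$ be the union of the translates of their boundary spheres, let $\Theta$ be an invariant tree dual to $\Pi$, and choose $o\in\Omega\setminus\Theta$. For primitive $w$, let $\ell_w$ be its axis in $\Theta$, and let $\Sigma_w$ be the sphere dual to an edge of $\ell_w$. These spheres are translates of two compact subsets of $\Omega$, so they form a thin family. Thus we have a spherical action with a $(1,4)$-system.

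Enumerate $F$, and put $\eps_k=4\cdot1000^{-k}$. Suppose that we have a spherical action $\rho_k$ of a quotient $G_k$ with a $(10^k,\eps_k)$-system. An infinite hyperbolic group has elements of infinite order. Take the first element of $F$ whose image in $G_k$ has infinite order, and let $u_k$ be a primitive root of this image. Apply Theorem \ref{fill} to $u_k$, with $Y_0$ the ball of radius $k$ in $G_k$. Then apply Theorem \ref{slow} with $\eps'=\eps_{k+1}$. We obtain a spherical action $\rho_{k+1}$ of $G_{k+1}=G_k/\langle\!\langle u_k^{n_k}\rangle\!\rangle$ with a $(10^{k+1},\eps_{k+1})$-system. Regarding all the $\rho_k$ as actions of $F$, we have
\[
\sup_{y\in\Sph^3}d\bigl(\rho_{k+1}(s)y,\rho_k(s)y\bigr)\leq\kappa10^k\eps_k+(10^{k+1}+1)\kappa\eps_k\leq48\kappa\cdot100^{-k}
\]
for every $s\in S$, and
\begin{equation}\label{orbit}
\rho_{k+1}(g)o=\rho_k(g)o\qquad\text{for all }g\in F\text{ of length at most }k.
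\end{equation}

Since $S$ is symmetric, both $\rho_k(s)$ and $\rho_k(s)^{-1}$ converge uniformly. So the $\rho_k$ converge to a homomorphism $\rho\colon F\to\Homeo^+(\Sph^3)$. A word that is trivial in $G_k$ is trivial in all later groups, so $\rho$ factors through the direct limit $\Gamma$ of the $G_k$. Every element of $F$ has finite order in some $G_k$, and this order is a power of $p$. Hence $\Gamma$ is a $p$-group.

By \eqref{orbit}, we have $\rho(g)o=\rho_k(g)o$ whenever $g$ has length at most $k$. As $o$ has trivial stabilizer in every $G_k$, it has trivial stabilizer in $\Gamma$, so $\Gamma$ acts faithfully. The orbit $\Gamma o$ contains a copy of the ball of radius $k$ in the infinite group $G_k$, for every $k$. Therefore $\Gamma$ is infinite.
\end{proof}

\end{document}
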